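\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[defn]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\hr}{\hat r}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Lie}{\mathcal{L}}

\title{Einstein metrics on non-minimal symplectic four-manifolds}
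\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Einstein metrics on blow-ups of symplectic $4$-manifolds of general type. Thus an Einstein $4$-manifold with $b^+>1$ and a non-zero Seiberg-Witten invariant need not be minimal, and the obstruction given by LeBrun's curvature inequalities is sharp up to a constant factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Seiberg-Witten invariants obstruct Einstein metrics on a smooth, closed, oriented $4$-manifold $X$. If $b^+(X)>1$ and the invariant of $\mathfrak s$ is non-zero, then every metric on $X$ satisfies
\[
32\pi^2 (c_1^+(\mathfrak s))^2\le\int_X\Big(\frac23R_g+2w_g\Big)^2d\mu_g ,
\]
where $R_g$ is the scalar curvature and $w_g$ is the lowest eigenvalue of $W^+_g$. LeBrun~\cite{L01} proved this inequality, and Furuta and Matsuo~\cite{FM} refined it by perturbing the Seiberg-Witten equations. Its best known consequence concerns blow-ups: if $M$ is a minimal symplectic $4$-manifold with $b^+(M)>1$ and $c_1^2(M)>0$, then $M\#k\cpb$ has no Einstein metric for $k\ge c_1^2(M)/3$.

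Are any blow-ups allowed at all? LeBrun~\cite{L09} asked this for complex surfaces of general type. To our knowledge, no Einstein metric has been known on any blow-up with $b^+>1$ and a non-zero Seiberg-Witten invariant, so a stronger curvature inequality might have excluded every $k\ge1$. We show that this is impossible. \emph{For every $k$ there is a minimal symplectic $4$-manifold $M$ with $b^+(M)>1$ and $c_1^2(M)>0$ such that $M\#j\cpb$ admits an Einstein metric for all $0\le j\le k$} (Theorem~\ref{thm:main}). It follows that the number of blow-ups can grow linearly with $c_1^2(M)$ (Corollary~\ref{cor:linear}). Our $M$ is a projective surface with its orientation reversed. The question for complex surfaces with their own orientation is not settled here.

The metrics are obtained by finding a small Taub-NUT bubble in a K\"ahler-Einstein surface whose Einstein operator has a spectral gap, and replacing it by Page's Taub-bolt metric~\cite{Pa}. Several ingredients have precedents. Mandel~\cite{Ma} studied Taub-NUT bubbles in degenerating families of K\"ahler-Einstein surfaces. There the size of the bubble is a modulus, whereas we fix it by branching along two geodesic curves that meet at a small angle. Agol~\cite{Ag} used nearly coincident geodesic hypersurfaces in a similar spirit. Fine and Premoselli~\cite{FP} and Guenancia and Hamenst\"adt~\cite{GH} studied Einstein metrics on covers branched along well separated geodesic submanifolds. The preprint~\cite{Kerr} builds Einstein metrics on $S^4$ from the Kerr metric and proposes a related surgery on hyperbolic manifolds. Andersson and Araneda~\cite{AA} established the infinitesimal rigidity of Hermitian gravitational instantons, following Wu~\cite{Wu}, LeBrun~\cite{L21}, and Biquard, Gauduchon, and LeBrun~\cite{BGL}. We prove the form of it that we need by their method.

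We fix some conventions. Einstein metrics are normalised by $\Ric_g=-g$. We write $P_g:=\Delta_L+2$, where $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian on symmetric $2$-tensors, and $P_g\ge c$ means that $(P_gh,h)\ge c\|h\|_2^2$ for compactly supported $h$. Bounded geometry means a lower bound on the injectivity radius and bounds on all derivatives of the curvature. We use two standard results.
\begin{itemize}
\item[(CY)] Let $\omega_0$ be a complete K\"ahler form of bounded geometry on a surface, and let $F$ be bounded with all its derivatives. For $s\in[0,1]$ the equation $(\omega_0+\ddb\varphi_s)^2=e^{\varphi_s+sF}\omega_0^2$ has a unique solution that is bounded with all its derivatives and defines a metric equivalent to $\omega_0$. It is continuous in $s$, and its bounds depend only on those of the data~\cite{CY}. A complex manifold has at most one complete K\"ahler-Einstein metric~\cite{MY}.
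\item[(K)] On a K\"ahler-Einstein manifold, $P_g$ preserves the Hermitian and the anti-Hermitian tensors. On the former, $P_g\ge2$. The latter embed in the $(0,1)$-forms with values in the holomorphic tangent bundle $T$, where $P_g$ is a fixed positive multiple of the $\db$-Laplacian~\cite{Ko}, \cite[12.92--12.93]{Be}.
\end{itemize}

We now describe the replacement in its simplest setting. Let $\ell>0$ and $\epsilon:=e^{-\pi/(2\ell)}$. On $\C^2$, put $z:=xy/\epsilon$ and define smooth functions $m$ and $r\ge|m|$ by
\begin{equation}\label{eq:mr}
|x|^2=\frac\epsilon2(r+m)e^{m/\ell},\qquad |y|^2=\frac\epsilon2(r-m)e^{-m/\ell}.
\end{equation}
Then $r$ is the length of $(m,2z)\in\R^3$. With $V:=1+\ell/r$, the form
\[
\omega_N:=\ddb(m^2+2|z|^2+2\ell r)=2V(i\,dz\wedge d\bar z+i\,\partial m\wedge\db m)
\]
is the K\"ahler form of the Taub-NUT metric~\cite{L91}
\[
g_N=V(dr^2+r^2g_{S^2})+V^{-1}\eta^2 .
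\]
Here $\eta$ is a connection form of period $4\pi\ell$ for the action $(e^{i\theta}x,e^{-i\theta}y)$. We denote by $K$ the generator with $\eta(K)=1$. The Taub-bolt metric is
\[
g_T=U(dr^2+Qg_{S^2})+U^{-1}\eta^2,\quad Q=\Big(r-\frac{3\ell}2\Big)\Big(r-\frac{3\ell}4\Big),\quad U=\frac{r(r-\ell)}Q .
\]
It is smooth and Ricci-flat on the manifold obtained from $\{r\ge3\ell/2\}$ by collapsing the circles of the boundary to a sphere, called the bolt. These are Hopf circles for the coordinates $(x,\bar y)$, so the manifold is $\C^2\#\cp$. Since $g_T-g_N=O(\ell/r)$, we can hope to pass from a K\"ahler-Einstein surface $Y$ with a small bubble to an Einstein metric on $Y\#\cp$. This is the blow-up of $\overline Y$ with the opposite orientation, and we will arrange that $\overline Y$ is symplectic.

We work equivariantly under the group $\Gamma$ of order $8$ generated by $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(ix,iy)$. It preserves $g_N$ and $g_T$. The product of the generators acts as $-1$ on $\R^3$ and reverses $K$.

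\section{The K\"ahler-Einstein model}\label{sec:model}

In this section we study a bounded domain whose K\"ahler-Einstein metric has a Taub-NUT bubble. We take $\epsilon$ small. Until Section~\ref{sec:closed}, constants are independent of $\epsilon$ unless stated otherwise, including those implicit in $O$ and $\asymp$.

Define a small angle $\alpha$ by $\sin\alpha=2\epsilon$, and put
\[
w:=z\cos\alpha+i(x^2+y^2),\qquad \Omega:=\{(x,y)\in\C^2 : |z|<1,\ |w|<1\}.
\]
We have $w-e^{\pm i\alpha}z=i(x\mp y)^2$. Hence $\Omega$ is a bounded pseudoconvex domain, and $(z,w)\colon\Omega\to\D^2$ is the cover of the bidisc with group $G=(\Z/2)^2$ branched along $D_\pm:=\{w=e^{\pm i\alpha}z\}$. The group $\Gamma\supset G$ consists of the lifts of $\pm1$.

Put $\tau:=1-|z|^2$, $\tau':=1-|w|^2$, $\rho:=\tau\tau'$, and $\omega_B:=-\ddb\log\rho$. For the graph $D$ of an automorphism $\gamma$ of $\D$, let
\[
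t_D:=|w-\gamma z|\big/\sqrt{(1-|\gamma z|^2)(1-|w|^2)} .
\]
This is a function of the distance to $D$, and $\ddb\log t_D=\omega_B/2$ off $D$. We abbreviate $t_\pm:=t_{D_\pm}=|x\mp y|^2/\sqrt\rho$ and $t:=t_++t_-$.

We have $r\le3$ on $\Omega$. We call $\{r\le1\}$ the \emph{centre} and put $\hr:=r+\ell$. On the centre, $A=O^*(f)$ means that $|\nabla^jA|\le C_jf\hr^{-j}$ for all $j\ge0$ with respect to $g_N$.

\subsection{Reference metrics}
Define
\[
u:=\frac{\pi/2-m}\ell+\frac12\log\rho,\qquad v:=\frac{\pi/2+m}\ell+\frac12\log\rho .
\]
By (\ref{eq:mr}), $t=(r+m)e^{-u}+(r-m)e^{-v}\asymp re^{-\min(u,v)}$. Put
\[
N:=\frac{u+v}\pi\sin\frac{\pi u}{u+v}
\]
where $u,v>0$, and $N:=0$ elsewhere. Then $N\le1/\ell$, and $N\asymp\min(u,v)$ where $u,v>0$. For a large constant $N_0$, let $H$ be a smooth function of $N$ that equals $-2\log(N+N_0)$ for $N\ge2$, is constant for $N\le1$, and has $|H'|+|H''|\le C/N_0$. Set
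\[
\psi:=-\log\rho+\log(1+t_+)+\log(1+t_-)+H+2\ell r\chi(r),\qquad\omega_0:=\ddb\psi,
\]
where the cut-off $\chi$ is $1$ for $r\le1/4$ and $0$ for $r\ge1/3$. Write $\beta:=dx/x$. The form
\[
\mu:=\ell^{-2}\omega_N^2=8\,i\,dz\wedge d\bar z\wedge i\beta\wedge\bar\beta
\]
is a constant multiple of Lebesgue measure. Define $F$ by $\omega_0^2=e^{\psi-F}\mu$.

\begin{proposition}\label{prop:ref}
There is an $N_0$ such that, for all small $\epsilon$, $\omega_0$ is a complete $\Gamma$-invariant K\"ahler form with the following properties.
\begin{enumerate}
\item On the centre, $\omega_0=\omega_N+O^*(r^2+\ell)$ and $F=O^*(\ell)$.
\item Each point with $r\ge1/2$ is the origin of a chart, by which we mean an at most $C/\ell$-to-one local biholomorphism from a polydisc of fixed size. In it, $\omega_0$ is uniformly equivalent to the Euclidean form, and $\omega_0$ and $F$ have bounded derivatives of each order. The first coordinate is a function of $z$, and $|dz|\asymp\tau$.
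\item On $\Omega$, $|F|\le Ce^{H/2}$ and $|d\psi|+|dH|+|\ddb H|\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The centre.} Here $|x|^2+|y|^2\le e^{-1/(2\ell)}$, so $t_\pm$ and $\rho-\tau^2$ are exponentially small with all their derivatives. Up to such errors, $\ell(N+N_0)-\cos m$ is $\ell$ times a uniformly smooth function of $(m,z)$ that is even in $m$. By (\ref{eq:mr}), $\ddb m=O^*(\ell/\hr^2)$. It follows that
\[
\omega_0=\omega_N+2(\tau^{-2}-1)\,i\,dz\wedge d\bar z+2\tan^2m\;i\,\partial m\wedge\db m+O^*(\ell).
\]
Since $r^2(1-V^{-1})=O^*(\ell)$, both $\omega_0^2/\omega_N^2$ and $\ell^{-2}e^\psi$ equal $(\tau\cos m)^{-2}+O^*(\ell)$. This proves (1), and (3) on the centre.

\emph{Charts where $t\ge t_0$.} Here $t_0$ is a small absolute constant. Let $\omega_1$ be $\ddb$ of the first three terms of $\psi$. As $\log t_\pm$ is plurisubharmonic,
\[
\omega_1\ge\omega_B+\sum_\pm\frac{i\,\partial t_\pm\wedge\db t_\pm}{t_\pm(1+t_\pm)^2}.
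\]
Say $t_-\ge t_0/2$ at the given point. If $t_+$ is also bounded below, we move the point to the origin by a product automorphism of $\D^2$ and use the resulting coordinates $(z',w')$. If $t_+$ is very small, we move $z$ to $0$ and $D_+$ to the diagonal, and use $(z',\sqrt{w'-z'})$. In both cases $\omega_1$ is uniformly Euclidean with bounded derivatives. Moreover $\omega_B^2=\rho^{-1}t_+t_-\mu$, so the logarithm of the ratio of $\omega_1^2$ to $\rho^{-1}(1+t_+)(1+t_-)\mu$ is bounded with all its derivatives.

\emph{Positivity where $r\ge1/2$.} We may assume $N\ge1$ and, by symmetry, $m\ge0$. By (\ref{eq:mr}), $\log(r+m)$ is a function of $\ell\log|x|^2$ and $z$ with bounded derivatives, and
\begin{equation}\label{eq:uv}
u=-\log|x|^2+\log(r+m)+\tfrac12\log\rho+\text{const},\qquad u+v=\log\rho+\pi/\ell .
\end{equation}
So $\partial u+\beta$, $\partial v-\beta$, $\ddb u$, and $\ddb v$ are bounded with respect to $\omega_B+\ell^2i\beta\wedge\bar\beta$. Where $N\ge2$, the gradient of $H$ in $(u,v)$ is $O(1/N_0)$, and its Hessian is
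\[
\frac{2\,dN^2}{(N+N_0)^2}+\frac{2\pi^2N\,(v\,du-u\,dv)^2}{(u+v)^4(N+N_0)} .
\]
This form is non-negative, is $O(1/N_0)$, and is at least $2(N+N_0)^{-2}$ on the vector $(1,-1)$. Therefore
\[
\ddb H\ge\frac{i\beta\wedge\bar\beta}{(N+N_0)^2}-\frac C{N_0}(\omega_B+\ell^2i\beta\wedge\bar\beta).
\]
Where $N\ge1$ and $t\ge t_0$, we have $|x|^2\asymp\sqrt\rho$, so $\beta$, $du$, and $dv$ are bounded with all their derivatives in the charts above. This region contains $\{1\le N\le2\}$, where we thus get $\ddb H\ge-(C/N_0)\omega_1$. These constants $C$ do not depend on $N_0$. We fix $N_0$ large and assume $\ell N_0\le1$. Then $\omega_0\ge\omega_1/2$, and
\begin{equation}\label{eq:pos}
\omega_0\ge\frac12\omega_1+\frac{i\beta\wedge\bar\beta}{2(N+N_0)^2}\qquad\text{where }N\ge2 .
\end{equation}
Completeness follows, as do (2) and (3) where $t\ge t_0$.

\emph{Charts where $t\le t_0$ and $r\ge1/2$.} Let $p$ be such a point with $m\ge0$, and put $n:=u(p)\asymp N(p)$. We use
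\[
z':=\frac{z-z(p)}{\tau(p)},\qquad x':=\frac1n\log\frac x{x(p)}
\]
on a polydisc of small fixed radius. We have $|x(p)|^2\asymp\tau e^{-n}$, $|y|\le\epsilon/|x|$, and $\epsilon^2\le C\tau^2e^{-2n}$. Hence $|x|^2+|y|^2+|w-z|\le C\tau e^{-n/2}$ on the polydisc, which therefore maps into $\Omega$ if $t_0$ is small. The multiplicity is at most $Cn$. By (\ref{eq:uv}), $u$ and $v$ differ from $u':=u(p)-2n\re x'$ and $v':=v(p)+2n\re x'$ by functions that are bounded with all their derivatives. Thus, in every $C^j$,
\[
\psi=-2\log\tau-2\log N(u',v')+O(1/n).
\]
The leading part $\psi'$ has $\ddb\psi'=2\tau^{-2}i\,dz\wedge d\bar z+2N(u',v')^{-2}i\beta\wedge\bar\beta$, whose square is exactly $e^{\psi'}\mu$. Together with (\ref{eq:pos}), this gives (2), $F=O(1/n)$, and (3).
\end{proof}

The last construction also gives charts on $\{r\ge r_1\}$ for any fixed $r_1>0$. We write $\|A\|_{j,\nu}$ for the supremum of $\hr^{-\nu}$ times the local $C^{j,1/2}$-norm of $A$, in which a derivative of order $a$ is weighted by $\hr^a$. The local norms are taken in the charts or, on the centre, on local covers of balls of radius $c\hr$ that unwrap the short circles. Schauder estimates hold uniformly in these norms.

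\subsection{Bubbling}
We need one linear estimate on the Taub-NUT space.

\begin{proposition}\label{prop:lap}
Let $1<\nu<2$. Every compactly supported $\Gamma$-invariant function $\varphi$ on $(\C^2,g_N)$ satisfies $\|\varphi-\varphi(0)\|_{2,\nu}\le C_\nu\|\Delta\varphi\|_{0,\nu-2}$.
\end{proposition}

\begin{proof}
By scaling we may take $\ell=1$. If the estimate fails, Schauder theory gives invariant functions with $\varphi_j(0)=0$, $\max\hr^{-\nu}|\varphi_j|=1$, and $\|\Delta\varphi_j\|_{0,\nu-2}\to0$. If the maximum points go to infinity, rescaling yields a non-zero harmonic function on $\R^3\setminus\{0\}$ bounded by $r^\nu$. This is impossible since $\nu\notin\Z$. Otherwise we obtain a non-zero invariant harmonic function $\varphi=O(\hr^\nu)$ with $\varphi(0)=0$. The harmonic function $K^2\varphi=O(\hr^{\nu-2})$ vanishes, so $K\varphi=0$ by periodicity. Hence $\varphi$ is a harmonic function on $\R^3$ of subquadratic growth, and is linear. It is also even, a contradiction.
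\end{proof}

\begin{proposition}\label{prop:bubble}
The complete K\"ahler-Einstein metric $g$ of $\Omega$ is uniformly equivalent to $\omega_0$ and has uniformly bounded derivatives in the charts. There is a $\kappa>0$ such that $g=g_N+O^*(r^2+\ell^\kappa)$ on the centre.
\end{proposition}

\begin{proof}
Let $\varphi_s$ be given by (CY). It is $\Gamma$-invariant, and $\omega_0+\ddb\varphi_1$ is the K\"ahler form of $g$. Choose $A$ with $|F|\le Ae^{H/2}/2$, and put $b:=Ae^{\delta H}$. Since $H\le0$ and $|\ddb b|\le C\delta b$, a small fixed $\delta>0$ gives
\[
|F|\le b/2,\qquad\big|\log\big((\omega_0\pm\ddb b)^2/\omega_0^2\big)\big|\le b/2 .
\]
The Omori-Yau maximum principle yields $|\varphi_s|\le b$. Thus $\varphi_s$ is uniformly bounded, and is $O(\ell^{2\delta})$ on the centre.

Put $\nu:=2-\delta/2$, and let $r_1$ and $a_1$ be small constants. Let $a(s)$ be the norm $\|\ddb\varphi_s\|_{0,0}$ over $\{r\le r_1\}$, and suppose that $a(s)\le a_1$. On $\{r\ge r_1/4\}$ the curvature of $\omega_0$ and $\ddb F$ are bounded, and on its boundary $\ddb\varphi_s$ is bounded. The Aubin-Yau second order estimate on this region shows that $\omega_0+\ddb\varphi_s\asymp\omega_0$ on $\Omega$. The Evans-Krylov and Schauder estimates then bound every derivative of $\varphi_s$ on $\{r\ge r_1/2\}$. By interpolation, $\varphi_s=O^*(\ell^\delta)$ on $\{r_1/2\le r\le1\}$.

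Cut off $\varphi_s$ between $r_1$ and $2r_1$, subtract $\varphi_s(0)$, and let $I$ be the $\|\cdot\|_{2,\nu}$-norm of the result. On $\{r\le r_1\}$ the equation reads
\[
\operatorname{tr}_{\omega_N}\ddb\varphi_s=\varphi_s+sF+O(r_1^2+\ell+a_1)\cdot\ddb\varphi_s .
\]
Proposition~\ref{prop:lap} therefore gives
\[
I\le C(r_1)\ell^\delta+C(r_1^2+\ell+a_1)I ,
\]
where the last constant does not depend on $r_1$ or $a_1$. We choose $r_1$ and $a_1$ so that the last term can be absorbed. Then $a(s)\le C\ell^{\nu-2}I\le C\ell^{\delta/2}<a_1$ for small $\epsilon$. Since $a$ is continuous and $a(0)=0$, these estimates hold for all $s$. Schauder estimates now give $\ddb\varphi_1=O^*(\ell^{\delta/2})$ on the centre.
\end{proof}

Hardy's inequality on $\R^3$ gives $\int|f|^2/(r\hr)\le4\int|df|^2$ for compactly supported functions on the Taub-NUT space. Consequently, tensors on $(\Omega,g)$ satisfy
\begin{equation}\label{eq:hardy}
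\|f/\hr\|_2\le C\|f\|_{H^1}.
\end{equation}

\subsection{Spectral gap}
The next estimate is what allows us to keep the size of the bubble fixed during the gluing.

\begin{theorem}\label{thm:gap}
On $\Gamma$-invariant tensors of $(\Omega,g)$ we have $P_g\ge c$, with $c>0$ independent of $\epsilon$. On all tensors we have $P_g\ge c_\epsilon>0$.
\end{theorem}

\begin{proof}
By (K) and the Hodge star, it suffices to prove $\|f\|\le C(\|\db f\|+\|\db^*f\|)$ for $T^*$-valued $(2,1)$-forms. We will show:
\begin{itemize}
\item[($*$)] For $q=1,2$, every $\db$-closed $T^*$-valued $(2,q)$-form $f\in L^2$ has a primitive of norm at most $C\|f\|$. The constant is uniform for invariant $f$.
\end{itemize}
This is enough. Indeed, it lets us write a compactly supported $(2,1)$-form as $f=\db a+b$ with $\|b\|\le C\|\db f\|$ and $\|a\|\le C\|f-b\|$, and then $\|f\|^2=(a,\db^*f)+(b,f)$.

\emph{Step 1: scalar forms.} Let $\phi$ be continuous and plurisubharmonic. We claim that ($*$) holds for scalar forms in $L^2(e^{-\phi})$, with a uniform constant. This is the Donnelly-Fefferman estimate~\cite{DF}, and we recall the argument of~\cite{BC}. We may use the metric $\omega_0$ and work on a relatively compact pseudoconvex subdomain. Let $s$ be the solution of $\db s=f$ that is minimal in $L^2(e^{-\phi-\delta\psi})$. Then $se^{\delta\psi}$ is orthogonal to $\ker\db$ in $L^2(e^{-\phi-2\delta\psi})$. H\"ormander's estimate for $(2,q)$-forms with a weight of curvature at least $2\delta\omega_0$~\cite{De} gives
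\[
\int|s|^2e^{-\phi}\le\frac1{2\delta}\int|f+\delta\,\db\psi\wedge s|^2e^{-\phi}.
\]
Since $|d\psi|\le C$, a small fixed $\delta$ proves the claim.

\emph{Step 2: two weights.} The vector field $\xi:=x\partial_x-y\partial_y$ spans $\ker dz$ away from the origin. Put $B_a:=\{|x|^2+|y|^2<a\epsilon\ell\}$. On $B_4$, the metric $\ell^{-2}g$ is uniformly Euclidean in the coordinates $(x,y)/\sqrt{\epsilon\ell}$. We claim that there are continuous $\Gamma$-invariant plurisubharmonic functions $\phi_1$ and $\phi_2$ with
\begin{equation}\label{eq:weights}
|\xi|^2\asymp e^{\phi_1},\qquad|dz|^2\asymp e^{-\phi_2}\qquad\text{outside }B_1,
\end{equation}
such that the upper bounds also hold on $B_1$, and $e^{\phi_1}\asymp\ell^2$ on the centre.

We take $\phi_2:=-2\log\tau$. Since $\xi$ contracts $\beta\wedge dz$ to $dz$, outside $B_1$ we have
\[
|\xi|^2\asymp\tau^2e^\psi\asymp\frac\tau{\tau'}\,\frac{(1+t_+)(1+t_-)}{(1+N)^2}.
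\]
Put $s_\pm:=|x\mp y|^2/\tau'$, whose logarithms are plurisubharmonic. Let $\Theta(a)$ be the increasing convex function that equals $-2\log|a|$ for $a\le-2$ and has slope $1$ afterwards. Then
\[
\phi_1:=\log\big(s_+s_-+e^{\Theta(\log(s_++s_-))}+\ell^2\big)
\]
is plurisubharmonic. If both $t_\pm\ge1$, then both $s_\pm\ge c$, and $|\xi|^2\asymp s_+s_-\asymp e^{\phi_1}$. Otherwise $\tau\asymp\tau'$ and $s_\pm\asymp t_\pm$. Both quantities are then comparable to $t$ if $t\ge1$, to $(1+|\log t|)^{-2}$ if $t\le1$ and $r\ge1/2$, and to $\ell^2$ on the centre. This proves the claim.

Let $e$ be the $(1,0)$-form orthogonal to $dz$ with $e(\xi)=1$. Then
\begin{equation}\label{eq:e}
|e|\asymp e^{-\phi_1/2},\qquad|\db e|\le C|e|/\hr\qquad\text{outside }B_1 .
\end{equation}
On the centre this follows from $|\nabla\xi|\le C\ell/\hr$. In a chart it holds because $\xi$ is a holomorphic multiple of the second coordinate field.

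\emph{Step 3: proof of $(*)$.} Let $f$ be invariant. It has an invariant primitive on $B_4$ of norm at most $C\ell\|f\|$. Subtracting $\db$ of a cut-off of this primitive, we may assume that $f=0$ on $B_3$.

Let $\|\cdot\|_*$ be the $L^2$-norm for $g$ and an invariant weight that is comparable to $e^{-\phi_1}$ and constant on the centre. By Step 1, the minimal solution of $\db s=f(\xi)$ satisfies $\|s\|_*\le C\|f\|$. Minimality gives $\db^*s=0$ on the centre. The Weitzenb\"ock formulae for $(2,0)$- and $(2,1)$-forms involve only the Ricci curvature. Applying them and (\ref{eq:hardy}) to a cut-off of $s$, we obtain
\begin{equation}\label{eq:s}
\|s/\hr\|_*\le C\|f\| .
\end{equation}
If $q=2$, then $s$ is closed on $B_3$. As above we modify it by an exact form so that it vanishes on $B_2$, keeping (\ref{eq:s}), and we put $\tilde s:=s\otimes e$. If $q=1$, then $s$ is holomorphic on $B_3$. It is invariant under $(x,y)\mapsto(ix,iy)$, which reverses $dx\wedge dy$, so $s(0)=0$. Hence on $B_2$ it is the contraction with $\xi$ of a holomorphic $T^*$-valued form of norm at most $C\ell\|f\|$. We let $\tilde s$ interpolate between this form on $B_1$ and $s\otimes e$ outside $B_2$.

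In both cases $\tilde s(\xi)=s$, and $\|\tilde s\|+\|\db\tilde s\|\le C\|f\|$ by (\ref{eq:e}) and (\ref{eq:s}). The closed form $f-\db\tilde s$ vanishes on $B_1$ and annihilates $\xi$, so it is $f'\otimes dz$ for a closed scalar form $f'$. Step 1 with the weight $\phi_2$, together with (\ref{eq:weights}), completes the primitive.

For general $f$, only the equality $s(0)=0$ may fail. We restore it by subtracting a multiple of $dx\wedge dy$, whose norm is finite because $e^{-\phi_1}\le\ell^{-2}$. The constants then depend on $\epsilon$.
\end{proof}

\section{The Einstein metrics}

In this section we replace the bubble by the Taub-bolt metric, first in $\Omega$ and then in closed surfaces.

\subsection{Rigidity of the bolt}
We take $\ell=1$ in this subsection.

\begin{proposition}\label{prop:bolt}
Let $h$ be a $\Gamma$-invariant symmetric $2$-tensor on the Taub-bolt space with $\Delta_Lh=0$ and $|h|=O(r^{-1/4})$. Then $h=0$.
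\end{proposition}

\begin{proof}
The trace and divergence of $h$ are harmonic and decay, so they vanish. Since $\Rm=O(r^{-3})$, we have $\Delta|h|\ge-Cr^{-13/4}$. The barrier $r^{-1}-r^{-5/4}$ and Schauder estimates give $h=O^*(1/r)$ at infinity. The metrics $g_s:=g_T+sh$ are Ricci-flat modulo $s^2$. We compute modulo $s^2$, and a dot denotes the derivative at $s=0$.

\emph{Step 1: $g_s$ is conformally K\"ahler.} For one orientation, $W^+$ of $g_T$ has eigenvalues proportional to $r^{-3}(2,-1,-1)$, with a positive constant. Let $r_s$ be the fixed multiple of the $(-1/3)$-rd power of the top eigenvalue for $g_s$ that equals $r$ at $s=0$. We work with the metric $r_s^{-2}g_s$. Take a local oriented orthogonal frame $\sigma_1,\sigma_2,\sigma_3$ of $\Lambda^+$, of length $\sqrt2$, with $\sigma_1$ the top eigenvector. Put $\sigma:=\sigma_2+i\sigma_3$, which has type $(2,0)$, and write
\[
\nabla\sigma_1=a\otimes\sigma_2+b\otimes\sigma_3,\quad A:=a+ib,\quad r_sW^+(\sigma)=c_0\big(-\tfrac12\sigma+\Psi\big).
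\]
Here $c_0>0$ is the top eigenvalue of $r_sW^+$, which is constant, and $\Psi$ is a multiple of $\bar\sigma$. Both $A$ and $\Psi$ vanish at $s=0$.

By the conformal covariance of the Bianchi identity, $r_sW^+$ is closed as a $\Lambda^+$-valued $2$-form. With $D$ the induced exterior derivative on $\sigma_1^\perp$, its components give
\[
d\sigma_1=0,\qquad D\Psi=-\tfrac32A\wedge\sigma_1 .
\]
The first equation says that $A$ has type $(0,1)$. The structure equation of $\Lambda^+$ gives $(DA)^+=i(W^++R/12)(\sigma)$. Since $\sigma\wedge\sigma=0$, we find
\[
d\big(\dot A\wedge\overline{\dot\Psi}\big)=i\Big(\frac{c_0}r\,\dot\Psi\wedge\overline{\dot\Psi}+\frac32\,i\,\overline{\dot A}\wedge\dot A\wedge\sigma_1\Big).
\]
Both terms in the bracket are non-negative. The $3$-form on the left is globally defined and is $O(r^{-3})$ for $g_T$, while the level sets of $r$ have volume $O(r^2)$. Stokes' theorem gives $\dot A=0$. So $r_s^{-2}g_s$ is K\"ahler, with a complex structure $J_s$.

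\emph{Step 2: $h$ is circle invariant.} The formula for the conformal change of $\Ric$ shows that the K\"ahler Hessian of $1/r_s$ is Hermitian. Hence $K_s:=\pm J_s\operatorname{grad}_{g_s}r_s$ is a holomorphic Killing field, where the sign is chosen so that $K_0=K$. Thus $\Lie_Kh+\Lie_{\dot K}g_T=0$, and $\dot K=O^*(1)$. Since $\Lie_Kh$ is trace-free and divergence-free, $\dot K$ is harmonic. So is $[K,\dot K]=O(1/r)$, which therefore vanishes. It follows that $\Lie_K^2h=0$, and $\Lie_Kh=0$ by periodicity. Now $\dot K$ is a bounded Killing field, hence a multiple of $K$. After multiplying $r_s$ by a constant $1+cs$, we have $K_s=K$.

\emph{Step 3: $h$ is a Lie derivative.} Off the bolt, the quotients of the level sets of $r_s$ are K\"ahler reductions, which the gradient flow identifies with a single Riemann sphere. After a circle invariant first order change of coordinates, we therefore have $r_s=r$ and
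\[
g_s=U_s(dr^2+e^fg_{S^2})+U_s^{-1}\eta_s^2,\qquad\eta_s(K)=1 .
\]
The trace of the Ricci-flat equation and its contraction with $K$ give Tod's equations~\cite{To}
\[
\Delta_{S^2}f+(e^f)_{rr}=2,\qquad\lambda U_s=r(rf_r-2),
\]
where $\lambda$ is a constant, equal to $9/4$ at $s=0$. The K\"ahler condition expresses $d\eta_s$ in terms of $U_s$ and $f$, and its restriction to a sphere is $\pm r^2\partial_r(r^{-2}U_se^f)$ times the area form. These formulae are derived by differentiating and by dividing by non-vanishing functions, so they hold modulo $s^2$.

In the new coordinates, the variation of $U_s^{-1}$ is $h(K,K)-(U^{-1})_r\,\dot r$. At infinity $\dot r=O(r)$, so $\dot U=O(1/r)$. Since $dr_s$ vanishes on the bolt, $\dot r=\text{const}+O(r-3/2)$ there, and the non-constant spherical modes of $\dot U$ are $O((r-3/2)^{-1})$. By the second of Tod's equations, a mode $f_l(r)$ of $\dot f$ of degree $l\ge1$ is bounded at infinity and at most logarithmic at the bolt. By the first, $p:=Qf_l$ solves
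\[
Qp''=l(l+1)p,\qquad p(3/2)=0 .
\]
The solutions are the multiples of a polynomial of degree $l+1$, namely $Q$ times the derivative of a rescaled Legendre polynomial. So $f_l=0$ for $l\ge2$, and $f_1$ is constant. We remove the latter by a conformal vector field of $S^2$.

Now $e^f=r^2+a_1r+a_0$. The condition $\dot U\to0$ gives $a_1=-\lambda$. The integral of $d\eta_s$ over a sphere is fixed, which gives $a_0=\lambda/2$. Hence $U_s^{-1}=(r^2-\lambda(r-\frac12))/(r^2-r)$, whose derivative at its larger zero $r_b$ is $(r_b-\frac12)^{-1}$. This derivative is the limit of $2\big|d|K|\big|$ at the bolt, which is $1$ for every smooth invariant metric because $K$ has period $4\pi$. Therefore $r_b$ and $\lambda$ do not vary, and $\dot f=\dot U=0$. Finally $\dot\eta$ is a closed, hence exact, form on $(3/2,\infty)\times S^2$. We conclude that $h=\Lie_Xg_T$ off the bolt for a circle invariant field $X$. We average $X$ over $\Gamma$.

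\emph{Step 4: $X$ is a Killing field.} The identity $\nabla^2X=\Rm*X+\nabla h$, written schematically, is a linear differential equation with smooth coefficients for $(X,\nabla X)$ along curves. It shows that $X$ extends smoothly across the bolt, which has codimension two, and that $X=O(r)$. Since $h$ is trace-free and divergence-free, $\nabla^*\nabla X=0$.

Express $X$ in terms of $K$ and the horizontal lifts of the coordinate fields of $\R^3$. If $X=O(r^a)$, then its components have Euclidean Laplacian $O(r^{a-3})$. Taking $a=1$, we see that they are linear up to $O(r^{1/2})$. As $h$ decays, the linear part is an infinitesimal rotation of $\R^3$, and we subtract a $\Gamma$-invariant Killing field with this linear part. Taking $a=1/2$, we see that the components now tend to constants. These vanish, because an element of $\Gamma$ reverses all four frame fields. The maximum principle gives $X=0$.
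\end{proof}

\subsection{Gluing}
Let $(Z,g)$ be a complete oriented Einstein $4$-manifold of bounded geometry with an isometric action of $\Gamma$. Let $O$ be a finite set of fixed points near which the action is that on $\C^2$. We denote by $Z_O$ the connected sum of $Z$ with one $\cp$ at each point of $O$, formed equivariantly as in the Introduction.

\begin{defn}
The pair $(Z,O)$ is \emph{admissible} if $Z_O$ has a $\Gamma$-invariant Einstein metric $\hat g$ such that $\hat g-g$ lies in every Sobolev space $H^j$ outside a compact set, and $P_{\hat g}$ is invertible on $\Gamma$-invariant $L^2$-tensors.
\end{defn}

We solve the Einstein equation near a metric $\tilde g$ in the Bianchi gauge:
\begin{equation}\label{eq:gauge}
\Ric_{\tilde g+h}+\tilde g+h+\delta^*_{\tilde g+h}\zeta=0,\qquad\zeta:=\delta_{\tilde g}h+\tfrac12d\operatorname{tr}_{\tilde g}h .
\end{equation}
The linearisation at $h=0$ is $P_{\tilde g}/2$. For a solution, the Bianchi identity of $\tilde g+h$ gives $\nabla^*\nabla\zeta=\Ric(\zeta)$.

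\begin{theorem}\label{thm:glue}
The pair $(\Omega,\{0\})$ is admissible for every sufficiently small $\epsilon$.
\end{theorem}

\begin{proof}
Fix a small $r_2>0$. Take cut-off functions of $r$ such that $\chi_1$ rises from $0$ to $1$ on $[2\ell,3\ell]$ and $\chi_2$ falls from $1$ to $0$ on $[r_2,2r_2]$. Put
\[
\tilde g:=g_N+\chi_1(g-g_N)+\chi_2(g_T-g_N),\qquad P:=P_{\tilde g}.
\]
This metric equals $g_T$ near the bolt and $g$ for $r\ge2r_2$. Norms now refer to $\tilde g$, and $\hr\asymp r$. The inequality (\ref{eq:hardy}) remains true, by the one-dimensional Hardy inequality and $Q\ge(r-3\ell/2)^2$. On $\Gamma$-invariant tensors we use
\[
\|h\|_\cX:=\ell^{-1/4}\|h\|_{2,-1/4}+\ell^{-3/4}\|h\|_{H^1},\qquad
\|f\|_\cY:=\ell^{-1/4}\|f\|_{0,-9/4}+\ell^{-3/4}\|rf\|_2 .
\]

The error $E:=\Ric_{\tilde g}+\tilde g$ is supported in $\{r\le2r_2\}$. Where both cut-offs equal $1$, the tensor $\Ric_{\tilde g}-\Ric_g-\Ric_{g_T}+\Ric_{g_N}$ is controlled by the product of $g-g_N=O^*(r^2+\ell^\kappa)$ and $g_T-g_N=O^*(\ell/r)$. This and a direct estimate in the remaining regions give $E=O^*(\ell^{1+\kappa}r^{-3}+\ell r^{-1})$. The volume element in $r$ is $O(\ell r^2)\,dr$, so $\|E\|_\cY\to0$ as $\epsilon\to0$.

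We claim that
\begin{equation}\label{eq:apriori}
\|h\|_\cX\le C\|Ph\|_\cY .
\end{equation}
Otherwise there is a sequence with $\epsilon\to0$, $\|h\|_\cX=1$, and $\|Ph\|_\cY\to0$. Fix a large $L$ and a small $r_3>0$, and consider three regions.

On $\{r\le2L\ell\}$ we have $\sup|h|\to0$, since every limit of $h$ at the scale $\ell$ vanishes by Proposition~\ref{prop:bolt}.

To treat $\{r\ge r_3\}$, let $k$ be an invariant tensor supported in $\{r\ge L\ell\}$. We have $|\Rm_g|\le C(\ell/r+\ell^\kappa)r^{-2}+C$. By (\ref{eq:hardy}), $(P_gk,k)\ge\frac12\|\nabla k\|_2^2-C\|k\|_2^2$, and Theorem~\ref{thm:gap} improves this to $(P_gk,k)\ge c\|k\|_{H^1}^2$. The same holds for $P$, because $\tilde g-g=O^*(1/L)$ on the support of $k$. Take $k=\chi h$, where $\chi$ rises from $0$ to $1$ on $[L\ell,2L\ell]$. Then
\[
c\|\chi h\|_{H^1}^2\le(Ph,\chi^2h)+\|d\chi\otimes h\|_2^2\le C\|rPh\|_2\|\chi h\|_{H^1}+C_L\ell^2 .
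\]
The region $\{r\le2L\ell\}$ contributes at most $C_L\ell^2$ to $\|h\|^2_{H^1}$. Hence $\|h\|_{H^1}=o(\ell^{3/4})$. The charts have multiplicity at most $C/\ell$, so elliptic estimates give
\[
\sup_{r\ge r_3}|h|\le C\big(\ell^{-1/2}\|h\|_2+\|Ph\|_{0,-9/4}\big)=o(\ell^{1/4}).
\]

On $\{L\ell\le r\le r_3\}$, the quantity $r^2|\Rm|$ is small, and $r^{9/4}\Delta r^{-1/4}$ is close to $-3/16$. Since $\Delta|h|\ge-|Ph|-C|\Rm||h|$, the maximum principle bounds $r^{1/4}|h|$ by its boundary values and $C\|Ph\|_{0,-9/4}$.

Altogether $\sup(r/\ell)^{1/4}|h|\to0$. Schauder estimates give $\|h\|_\cX\to0$, and this contradiction proves (\ref{eq:apriori}).

For fixed $\epsilon$, the self-adjoint operator $P$ agrees with $P_g$ outside a compact set, so its essential spectrum lies in $[c_\epsilon,\infty)$. By elliptic regularity and (\ref{eq:apriori}), it has no invariant $L^2$-kernel. It is therefore invertible on invariant tensors, and $P^{-1}\colon\cY\to\cX$ is uniformly bounded. The non-linear part $\mathcal Q(h)$ of (\ref{eq:gauge}) consists of terms of the types $h*\nabla^2h$, $\nabla h*\nabla h$, and $\Rm*h*h$. Using $\|h\|_{2,0}\le C\|h\|_\cX$ and (\ref{eq:hardy}), we get
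\[
\|\mathcal Q(h)-\mathcal Q(h')\|_\cY\le C(\|h\|_\cX+\|h'\|_\cX)\|h-h'\|_\cX
\]
on a small ball. The contraction principle yields a solution with $\|h\|_\cX\le C\|E\|_\cY\to0$. It is smooth and lies in every $H^j$ by elliptic regularity.

Put $\hat g:=\tilde g+h$. Then $|\Ric_{\hat g}+\hat g|\le C\|h\|_\cX r^{-2}$, so the equation for $\zeta$ gives $\|\zeta\|_{H^1}^2\le C\|h\|_\cX\|\zeta/r\|_2^2$. By (\ref{eq:hardy}), $\zeta=0$ and $\hat g$ is Einstein. Finally, $P_{\hat g}-P\colon\cX\to\cY$ has norm $O(\|h\|_\cX)$, so $P_{\hat g}$ has no invariant $L^2$-kernel. Its essential spectrum is positive because $h$ decays at infinity.
\end{proof}

\subsection{Closed surfaces}\label{sec:closed}
We now fix $\epsilon$ so that Theorem~\ref{thm:glue} applies and $e^{i\alpha/2}\in\Q(i)$. This is possible because rational points are dense in the circle. Note that $e^{i\alpha}$ is not a root of unity. Constants may depend on $\epsilon$ from here on. The following proposition will be used twice.

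\begin{proposition}\label{prop:transplant}
Let $(Z,\{o\})$ be admissible. Let $(Z_j,g_j)$ be complete Einstein $\Gamma$-manifolds of uniformly bounded geometry with $P_{g_j}\ge c>0$ on invariant tensors. Let $O_j\subset Z_j$ consist of a fixed number of fixed points whose mutual distances tend to infinity. Assume that $Z_j$, based at any of these points, converges to $(Z,o)$ smoothly, equivariantly, and with its orientation. Then $(Z_j,O_j)$ is admissible for large $j$.
\end{proposition}

\begin{proof}
Let $L_j\to\infty$ so slowly that $g_j-g\to0$ in every $C^a$ and $H^a$ on the balls of radius $2L_j$ about $O_j$. Define $\tilde g_j$ to be $\hat g$ within distance $L_j$ of $O_j$ and $g_j$ beyond distance $L_j+1$, with an invariant interpolation. Its error tends to zero in $H^4$. Beyond distance $L_j/2$, $\tilde g_j-g_j\to0$ in $C^2$.

Take an invariant cut-off $\chi$ that falls from $1$ to $0$ between the distances $L_j/2$ and $L_j$, with derivatives tending to zero. We apply the invertibility of $P_{\hat g}$ to $\chi h$ and that of $P_{g_j}$ to $(1-\chi)h$, and obtain
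\[
\|h\|_{H^2}\le C\|P_{\tilde g_j}h\|_2+o(1)\|h\|_{H^2}
\]
for invariant $h$. By self-adjointness and elliptic regularity, $P_{\tilde g_j}\colon H^6\to H^4$ has a uniformly bounded inverse on invariant tensors. The inverse function theorem solves (\ref{eq:gauge}) with $h\to0$ in $H^6\subset C^3$, and $h$ lies in every $H^a$. The Ricci curvature of $\tilde g_j+h$ is negative, so $\zeta=0$. Invertibility survives this small perturbation.
\end{proof}

The matrices
\[
\begin{pmatrix}a&\sqrt3\,b\\ \sqrt3\,\bar b&\bar a\end{pmatrix},\qquad a,b\in\Z[i],
\]
form an order $\mathcal O$ in a quaternion division algebra over $\Q$. For $n\ge3$, the elements of $1+n\mathcal O$ of determinant one form a torsion-free cocompact lattice $\Lambda(n)\subset\mathrm{SU}(1,1)$. It is normalised by the involution $\iota(z)=-z$. The rotations $\gamma_\pm:=\operatorname{diag}(e^{\pm i\alpha/2},e^{\mp i\alpha/2})$ lie in $d^{-1}\mathcal O$ for some integer $d$, so they commensurate $\Lambda(n)$. Let $\mathcal D_\pm$ be the locally finite family of graphs in $\D^2$ of the elements of $\Lambda(n)\gamma_\pm\Lambda(n)$. Each family is preserved by $\Lambda(n)\times\Lambda(n)$ and by $-1$.

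\begin{proposition}\label{prop:sep}
Let $L>0$ and let $n$ be large. Then distinct graphs of the same family have distance greater than $L$. Two graphs of opposite families at distance at most $L$ are carried onto $D_+\cup D_-$ by a product automorphism of $\D^2$.
\end{proposition}

\begin{proof}
Let $\gamma\in\Lambda(n)\gamma_a\Lambda(n)$ and $\gamma'\in\Lambda(n)\gamma_b\Lambda(n)$. Then
\[
\operatorname{tr}(\gamma^{-1}\gamma')-\operatorname{tr}(\gamma_a^{-1}\gamma_b)\in nd^{-2}\Z .
\]
If the graphs have distance at most $L$, then $\gamma^{-1}\gamma'$ moves some point by at most $2L$, so its trace is bounded. For large $n$ the two traces are equal. If $a=b$, the trace is $2$, and $\gamma=\gamma'$ because a division algebra has no non-trivial unipotent element. If $a\ne b$, then $\gamma^{-1}\gamma'$ is a rotation through $\pm2\alpha$.
\end{proof}

Let $Z_n\to\D^2$ be the $G$-cover obtained by adjoining square roots of defining functions of $\mathcal D_+$ and $\mathcal D_-$. For large $n$ it is smooth, and it agrees with $\Omega$ over a large ball about the origin. The lifts of $\pm1$ give an action of $\Gamma$ that fixes the point $o$ over the origin.

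\begin{proposition}\label{prop:Zn}
For large $n$, $Z_n$ has a complete K\"ahler-Einstein metric, and $(Z_n,\{o\})$ is admissible.
\end{proposition}

\begin{proof}
Let $\vartheta(t)$ be $\log(1+1/t)$, cut off between $t=t_1$ and $t=2t_1$ for a large fixed $t_1$. The form
\[
\omega':=2\omega_B+\sum_{D\in\mathcal D_+\cup\mathcal D_-}\ddb\vartheta(t_D)
\]
extends smoothly across the ramification locus. For large $n$, at most two terms of the sum are non-zero at any point. A term equals $\ddb\log(1+t_D)-\omega_B/2$ where $t_D\le t_1$, and is $O(1/t_1)$ with respect to $\omega_B$ elsewhere. As for $\omega_1$ in Proposition~\ref{prop:ref}, it follows that $\omega'\ge\omega_B/2$ is a complete K\"ahler form, and that the function
\[
F':=\log(\omega_B^2/\omega'^2)+\sum\vartheta(t_D)
\]
is smooth and bounded with all its derivatives. By Proposition~\ref{prop:sep}, these bounds and the bounds on the geometry are uniform in $n$. Since $\Ric(\omega')+\omega'=\ddb F'$, (CY) gives K\"ahler-Einstein metrics $g_n\asymp\omega'$ of uniformly bounded geometry.

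By uniqueness, $(Z_n,o)$ converges equivariantly to $(\Omega,0)$. With arbitrary base points, a limit of the $Z_n$ is $\Omega$, the double cover of $\D^2$ branched along one graph, or $\D^2$, with its complete K\"ahler-Einstein metric. The last two are also pointed limits of $\Omega$. So $P\ge c_\epsilon$ on all three by Theorem~\ref{thm:gap}. Consequently, for each $L$ and all large $n$, we have $P_{g_n}\ge c_\epsilon/2$ on tensors supported over a ball of radius $L$ in $\D^2$.

There are partitions $\sum\chi_a^2=1$ on $\D^2$ with supports of uniformly bounded diameter and $\sum|d\chi_a|^2$ arbitrarily small. To construct one, cut the upper half plane into overlapping horizontal strips of large hyperbolic width, cut each strip into long overlapping boxes, and take products. The identity
\[
(Ph,h)=\sum_a(P\chi_ah,\chi_ah)-\sum_a\|d\chi_a\otimes h\|_2^2
\]
now gives $P_{g_n}\ge c_\epsilon/4$ for large $n$. Proposition~\ref{prop:transplant} applies.
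\end{proof}

We fix such an $n$ and write $Z:=Z_n$. The lifts of $\Lambda(n)\times\Lambda(n)$ to $Z$ form a central extension by $G$, normalised by $\Gamma$. It splits over a subgroup of finite index, because the mod $2$ cohomology of a product of surface groups is generated in degree one. We intersect the $\Gamma$-conjugates of a splitting and pass to a further subgroup. This gives a group $\Pi$, normalised by $\Gamma$, that maps isomorphically onto $\Lambda\times\Lambda$ for a characteristic subgroup $\Lambda\subset\Lambda(n)$ of finite index. Put
\[
\Sigma:=\Lambda\backslash\D,\qquad S:=\Sigma\times\Sigma,\qquad Y_0:=\Pi\backslash Z .
\]
Then $Y_0$ is a closed K\"ahler-Einstein surface. It is a $G$-cover of $S$ branched along the images $C_\pm$ of $\mathcal D_\pm$, which are smooth, possibly disconnected, curves meeting transversally.

\begin{proposition}\label{prop:covers}
There is a $c>0$ such that $P\ge c$ on the $G$-invariant tensors of $\Pi'\backslash Z$ for every subgroup $\Pi'\subset\Pi$ of finite index.
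\end{proposition}

\begin{proof}
Otherwise, by (K), there are covers $\Pi_j\backslash Z$ and $G$-invariant $T$-valued $(0,1)$-eigenforms of norm one with eigenvalues tending to zero. Regard them as forms on $Y_0$ twisted by the flat unitary bundles with fibres $\ell^2(\Pi/\Pi_j)$. Elliptic estimates do not depend on the rank, so all their derivatives are uniformly bounded. Their pointwise ultralimit is a smooth, non-zero, $G$-invariant form $f$ with values in $T\otimes\cH$ and $\db f=\db^*f=0$. Here $\cH$ is the flat Hilbert bundle of a unitary representation of $\Lambda\times\Lambda$. Since $f$ cannot be exact, it suffices to prove that $H^1(Y_0,T\otimes\cH)^G=0$. (The Dolbeault lemma holds with values in a Hilbert space, by the usual Cauchy integral.)

Invariant vector fields on $Y_0$ are the vector fields on $S$ tangent to $C_\pm$. They form the kernel of the surjection $T_S\to N_+\oplus N_-$ onto the normal bundles. These bundles are isomorphic to the tangent bundles of $C_\pm$ and have negative curvature, so $H^0(N_\pm\otimes\cH)=0$. Hence our group is the kernel of
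\begin{equation}\label{eq:res}
H^1(S,T_S\otimes\cH)\to H^1(C_+,N_+\otimes\cH)\oplus H^1(C_-,N_-\otimes\cH).
\end{equation}

Consider a closed form $(a\,d\bar z+b\,d\bar w)\otimes\partial_z$ with values in $\cH$. On each curve $\Sigma\times\{w\}$, the operator $\db^*\db$ on sections of $T_\Sigma\otimes\cH$ is bounded below by a positive constant. After subtracting an exact form, we may therefore assume that $a\,d\bar z\otimes\partial_z$ is harmonic on each such curve. In the equation $\partial_{\bar w}a=\partial_{\bar z}b$, one side is harmonic and the other is exact. So $b=0$, and $a$ is holomorphic in $w$. The Laplacian in $w$ of $\|a\|^2$ is a positive multiple of $\|\partial_wa\|^2$, so integration shows that $a$ is independent of $w$. The same applies to the other factor. A class in $H^1(S,T_S\otimes\cH)$ is thus represented on $\D^2$ by a pair of harmonic Beltrami differentials $\mu_1(z)$ and $\mu_2(w)$ with values in a fixed Hilbert space.

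On the graph of $\gamma$, its image under (\ref{eq:res}) is represented by $\mu_1-\gamma^*\mu_2$, which is harmonic. For a class in the kernel we obtain $\mu_1=\gamma_+^*\mu_2=\gamma_-^*\mu_2$. So
\[
\mu_2=(1-|w|^2)^2\sum_{j\ge0}a_j\bar w^j\,d\bar w\otimes\partial_w
\]
is invariant under the rotation through $2\alpha$, which multiplies $a_j$ by $e^{-2i(j+2)\alpha}\ne1$. Hence $\mu_2=\mu_1=0$.
\end{proof}

\begin{theorem}\label{thm:closed}
For every $k\ge1$ there is a finite unramified cover $Y$ of $Y_0$ such that $Y\#j\cp$ admits an Einstein metric for all $0\le j\le k$.
\end{theorem}

\begin{proof}
Choose a decreasing sequence of characteristic subgroups $\Lambda_a\subset\Lambda$ of finite index with trivial intersection. The systoles of $\Sigma_a:=\Lambda_a\backslash\D$ tend to infinity. The fixed points of $\iota$ on $\Sigma_a$ are at least half a systole apart, so their number is small compared with the genus. By the Lefschetz formula, for large $a$ there is an $\iota$-invariant surjection $\Lambda_a\to\Z$. Let $\Lambda_a'$ be the preimage of $k\Z$, and let $Y_a$ be the cover of $Y_0$ corresponding to $\Lambda'_a\times\Lambda_a$.

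The group $\Lambda_a/\Lambda_a'$ acts on $Y_a$ and commutes with $\Gamma$. The orbit of $o$ consists of $k$ fixed points of $\Gamma$ whose mutual distances tend to infinity. Based at any of them, $Y_a$ converges equivariantly to $(Z,o)$. By Propositions~\ref{prop:Zn} and~\ref{prop:covers}, we may apply Proposition~\ref{prop:transplant} to any $j$ of these points.
\end{proof}

\section{LeBrun's obstruction}

In this section we reverse the orientation and compare the result with LeBrun's bound. The first step uses Gompf's observation~\cite{Go} that homologically essential Lagrangian surfaces can be made symplectic.

\begin{proposition}\label{prop:symp}
The surface $Y_0$ has a symplectic form that induces the opposite of its complex orientation.
\end{proposition}

\begin{proof}
Signs of $4$-forms refer to the complex orientation. Let $\sigma_0$ be the difference of the hyperbolic area forms of the two factors of $S$. Then $\sigma_0^2<0$, and $\sigma_0$ vanishes on $C_\pm$, which are locally graphs of isometries. The components of $C_+$ are disjoint and have negative self-intersection, and so do those of $C_-$. Hence the class dual to $C_--C_+$ is positive on every component of $C_+$ and negative on every component of $C_-$. Adding an exact form, we choose a representative that is pointwise positive on $C_+$ and pointwise negative on $C_-$. Let $\sigma$ be the pull-back to $Y_0$ of $\sigma_0$ plus a small positive multiple of this representative. Then $\sigma^2\le0$, with equality exactly on the ramification locus.

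Let $\chi$ have compact support in $[0,\infty)$, with $\chi(t)=t$ near $0$. The form
\[
\theta:=\ddb\Big(\sum_{D\in\mathcal D_-}\chi(t_D)-\sum_{D\in\mathcal D_+}\chi(t_D)\Big)
\]
is smooth on $Y_0$. Over $C_+\setminus C_-$, the form $\sigma$ is positive on the ramification curve and has a complex line as its kernel, on which $\theta$ is negative. Over $C_-\setminus C_+$ both signs are reversed. So $\sigma\wedge\theta<0$ at all these points.

Near a point over $C_+\cap C_-$, take coordinates $(p,q)$ in which the cover is $(p^2,q^2)$ and $\{p=0\}$ lies over $C_+$. Then
\[
\sigma=-a_1|p|^2\,i\,dp\wedge d\bar p+a_2|q|^2\,i\,dq\wedge d\bar q+\text{mixed terms of size }O(|pq|),
\]
and $\theta=-b_1\,i\,dp\wedge d\bar p+b_2\,i\,dq\wedge d\bar q$ at the origin, with all $a_i,b_i>0$. Hence $\sigma\wedge\theta\le0$ and $\theta^2<0$ on a neighbourhood of the origin, where $(\sigma+\delta\theta)^2<0$ for every $\delta>0$. Outside these neighbourhoods, compactness gives the same inequality for small $\delta>0$.
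\end{proof}

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is a closed minimal symplectic $4$-manifold $M$ with $b^+(M)>1$ and $c_1^2(M)>0$ such that $M\#j\cpb$ admits an Einstein metric of negative scalar curvature for all $0\le j\le k$. Each of these manifolds has a non-zero Seiberg-Witten invariant.
\end{theorem}

\begin{proof}
Let $Y$ be given by Theorem~\ref{thm:closed}, and put $M:=\overline Y$. It is symplectic by Proposition~\ref{prop:symp}. The manifold $M\#j\cpb$ is $Y\#j\cp$ with the opposite orientation, so it admits an Einstein metric.

Pulling back classes from $S$ shows that $b^\pm(Y)>1$. Being K\"ahler, $Y$ has a non-zero Seiberg-Witten invariant, and so it is not a connected sum of two manifolds with $b^+>0$~\cite{Wi}. In particular it has no $\cp$ summand, and $M$ is minimal. The Gauss-Bonnet and signature formulae for the Einstein metric on $M$ give
\[
c_1^2(M)=(2\chi+3\sign)(M)=\frac1{4\pi^2}\int_M\Big(\frac{R_g^2}{24}+2|W_g^+|^2\Big)d\mu_g>0 .
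\]
The blow-ups of $M$ are symplectic, so the last assertion is Taubes' theorem~\cite{Ta}.
\end{proof}

\begin{corollary}\label{cor:linear}
There are a constant $c>0$ and minimal symplectic $4$-manifolds $M_k$, $k\ge1$, with $b^+(M_k)>1$ and $k=c\cdot c_1^2(M_k)$, such that $M_k\#k\cpb$ admits an Einstein metric.
\end{corollary}

\begin{proof}
Let $M$ be the manifold of Theorem~\ref{thm:main} for one blow-up. Since $b_1(M)>0$, it has a connected cover $M_k$ of each degree $k$, which is minimal by the argument above. The manifold $M_k\#k\cpb$ covers $M\#\cpb$. We take $c:=1/c_1^2(M)$.
\end{proof}

\begin{remark}
The constant $1/3$ in LeBrun's obstruction therefore cannot be lowered to $c$, even for large $c_1^2$. Our proof gives no numerical value for $c$, and all our examples have infinite fundamental group.

The reversal of orientation is essential to the method. LeBrun's scalar curvature estimate~\cite{L96} gives $32\pi^2c_1^2(M)\le\int R_g^2\,d\mu_g$ on $M\#k\cpb$. For an Einstein metric, the formula for $2\chi+3\sign$ turns this into
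\[
\int\Big(\frac{R_g^2}{24}-|W^+_g|^2\Big)d\mu_g\ge2\pi^2k .
\]
The integrand vanishes for a metric that is K\"ahler in the given orientation, and it is non-positive on a Ricci-flat bubble. An example among non-minimal complex surfaces would thus need a different background metric.
\end{remark}

\end{document}
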